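\documentclass[12pt]{extarticle}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{strategy}[theorem]{Strategy}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\tC}{\widetilde{C}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\End}{\mathcal{E}nd}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}

\title{Brill-Noether Theory for Covers of Irrational Curves}
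\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute dimensions of Brill-Noether loci in three settings over a general curve $C$ of genus $g\geq 2$: general branched covers of $C$, vector bundles of any rank on $C$, and Hitchin spectral curves. The answer is the larger of the expected dimension and the dimension of the locus induced by line bundles on $C$.

For vector bundles we prove this, in each rank, for all but finitely many choices of genus, degree and number of sections. For covers and spectral curves we prove it in the ranges stated below. The proofs degenerate a general cover to a curve of compact type and use monodromy to decide which limit linear series have to occur.
\end{abstract}

\section{Introduction}

On a general curve of genus $h$ the variety $W^r_d$ has dimension $\rho(h,r,d)=h-(r+1)(h-d+r)$. A map of small degree to another curve produces additional linear series, and one would like to count them. By Serre duality we always assume $d\leq h-1$. A negative dimension means that the locus is empty. When the target is $\PP^1$ the count is known.

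\begin{theorem}[Pflueger \cite{Pflueger}, Jensen and Ranganathan \cite{JR}]
On a general $n$-gonal curve of genus $h$ one has
\[ \dim W^r_d=\max_{0\leq j\leq r}\{\rho(h,r-j,d)-jn\}. \]
\end{theorem}

This was refined by means of splitting loci in \cite{Larson,LLV}, and spectral covers of $\PP^1$ are treated in \cite{LV,Nollau}. Much less is known for a cover $\psi\colon\tC\to C$ of an irrational curve. There are results on \'etale cyclic covers \cite{Schwarz} and on double covers with few branch points \cite{Bud}. Nollau \cite{Nollau} described the pencils on Hitchin spectral curves of degree two by pushing line bundles down to $C$. To go on to more sections and higher degree in this way, one needs the dimensions of Brill-Noether loci of vector bundles on $C$. For these, components of the expected dimension are known to exist in a large range \cite{Teixidor}, small slopes are understood \cite{BGN}, and there are bounds of Martens type \cite{NBH}. On the other hand, components of excess dimension occur even on a general curve \cite{BF}.

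We show that the largest excess has a simple source. Let $\psi$ have degree $n\geq2$ and let $\tC$ have genus $h$. The \textbf{induced locus} is
\[ I^r_d(\tC)=\{\psi^*M(D): h^0(C,M)\geq r+1,\ D\geq0\}\subset W^r_d(\tC). \]
Put $k=r+1$ and $l=h-d+r$, so that $k\leq l$ and $\rho(h,r,d)=h-kl$. If $C$ is general of genus $g$ and $d\geq n(g+r)$, the induced locus has codimension
\[ \iota(k,l)=(n-1)(g+k-1)+l-\max\{n-k,0\}\lfloor g/k\rfloor \]
in $\Pic^d(\tC)$. In the following statements $\gamma_n$ is a constant which depends only on $n$. Section \ref{sec:covers} deals with general covers.

\begin{thmA}
Let $C$ be a general curve of genus $g\geq2$ and let $\tC\to C$ be a general cover of degree $n$ and genus $h>ng$.
\begin{itemize}
\item[(i)] For all $r$ and $d$ we have $\dim W^r_d(\tC)\leq\max\{\rho(h,r,d),\ h-\iota(k,l)+n^4\}$.
\item[(ii)] If $r\geq n$ and $n(g+r)\leq d\leq h-\gamma_n$, then
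\[ \dim W^r_d(\tC)=\max\{\rho(h,r,d),\ d-nr-(n-1)g\}. \]
\item[(iii)] If $d\leq h-\gamma_ng$, then $\dim W^r_d(\tC)=\dim I^r_d(\tC)$. In particular $\tC$ has a $g^r_d$ if and only if $C$ has a $g^r_e$ with $ne\leq d$.
\end{itemize}
\end{thmA}

In Section \ref{sec:bundles} we turn to the base curve. Let $\cB(k,l)$ be the locus, in the stack of all vector bundles of rank $n$ and Euler characteristic $k-l$ on $C$, where $h^0\geq k$. Its expected codimension is $kl$. Our main result is a Griffiths-Harris theorem in every rank.

\begin{thmB}
Let $C$ be a general curve of genus $g\geq2$, let $1\leq k\leq l$, and assume $\max\{g,l\}\geq\gamma_n$. Then
\[ \codim\cB(k,l)=\min\{kl,\ \iota(k,l)\}. \]
If $kl>\iota(k,l)$ and $V$ is general in a component of codimension $\iota(k,l)$, then all sections of $V$ lie in one line subbundle, or $k=l$ and the same holds for $K_C\otimes V^\vee$.
\end{thmB}

For each $n$ the hypothesis excludes only finitely many triples $(g,k,l)$. No component of $\cB(k,l)$ has codimension larger than $kl$, so we obtain:

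\begin{corollary}
In the situation of Theorem B assume $kl\leq\iota(k,l)$. Then every component of the corresponding Brill-Noether locus in the moduli space of stable bundles has dimension $n^2(g-1)+1-kl$.
\end{corollary}

Section \ref{sec:spectral} applies this to spectral curves in the cotangent bundle of $C$. They have genus $h=n^2(g-1)+1$.

\begin{thmC}
Let $n\geq3$, let $C$ be a general curve of genus $g\geq\gamma_n$ and let $\tC$ be a general Hitchin spectral curve of degree $n$ over $C$. If $n(r+1)\leq(n-2)(g-1)$, then
\[ \dim W^r_d(\tC)=\max\{\rho(h,r,d),\ \dim I^r_d(\tC)\}. \]
\end{thmC}

This range contains all pairs $(r,d)$ with $\rho(h,r,d)\geq0$. For these pairs, $W^r_d(\tC)$ has the expected dimension exactly when $kl\leq\iota(k,l)$. For $n=k=2$ this inequality becomes the condition $d\geq3g-3$ found in \cite{Nollau}.

\begin{remark}
We do not settle the finitely many exceptions in Theorem B, or larger $r$ in Theorem C. For a general cover, outside the ranges of (ii) and (iii), we prove only the bound (i).
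\end{remark}

\section{Preliminaries on covers and their Jacobians}

We work over $\mathbb{C}$. Throughout, $C$ is a general curve of genus $g\geq2$, $p\in C$ is a general point and $J=\Pic^0(C)$. We write $\Bun_n$ for the stack of vector bundles of rank $n$ on $C$. For a cover $\psi\colon\tC\to C$ we let $W(k,l)$ be the locus of line bundles with $\chi=k-l$ and $h^0\geq k$. It is the preimage of $\cB(k,l)$ under $\psi_*$. Both loci are determinantal, so their components have codimension at most $kl$.

Put $\kappa(k,l)=(n-1)(g+k-1)+l$. Then $\iota\leq\kappa$, with equality for $k\geq n$. From the definition one gets
\begin{equation}\label{eq:iota}
\iota(k,l)\leq l+\tfrac{k-1}{k}\,ng+nk,\qquad\text{and}\qquad
\iota(k,l)\geq l+\tfrac{k-1}{k}\,ng\quad\text{if }k\leq n.
\end{equation}

A smooth curve generates its Jacobian. Adding the curve to a proper closed subvariety of the Picard variety therefore raises the dimension by one. Hence
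\[ \dim I^r_d(\tC)=\max_e\{\rho(g,r,e)+d-ne\}, \]
where $e\leq g+r$, $ne\leq d$ and $\rho(g,r,e)\geq0$. For $d\geq n(g+r)$ the maximum is $h-\iota(k,l)$.

The \textbf{Petri map} of a vector bundle $V$ is
\[ H^0(V)\otimes H^0(K_C\otimes V^\vee)\to H^0(\End(V)\otimes K_C). \]
Its rank is the codimension of the Zariski tangent space at $V$ to the locus where $h^0$ is constant. For line bundles on $C$ it is injective \cite{Gieseker}.

We also need the pointed Brill-Noether theorem. For a line bundle $M$ of degree $e$ on $C$, let $s_1<s_2<\cdots$ be the integers $s$ at which $h^0(M((s-e)p))$ jumps. The numbers $g+j-1-s_j$ are nonnegative and almost all zero. Let $w(M)$ be their sum.

\begin{theorem}[Eisenbud and Harris \cite{EH86,EH87}]\label{thm:pointed}
The locus of $M\in\Pic^e(C)$ with $w(M)\geq b$ has codimension at least $b$.
\end{theorem}

Fix $h>ng$ and put $s=h-ng$. Let $\cH$ be the Hurwitz space of simply branched covers of $C$ of degree $n$ and genus $h$ with monodromy group $S_n$. There are $2s+2n-2\geq2n$ branch points, so $\cH$ is irreducible by \cite{GHS}. A general cover means a general point of $\cH$. We put $P=\Pic^0(\tC)/\psi^*J$.

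\begin{lemma}\label{lem:monodromy}
The monodromy of $\cH$ on $H_1(P,\QQ)\cong\ker(\psi_*\colon H_1(\tC,\QQ)\to H_1(C,\QQ))$ is Zariski dense in the symplectic group.
\end{lemma}

\begin{proof}
Build a member of $\cH$ by gluing $n$ copies of $C$ crosswise along disjoint slits in a disc. Use $s+1$ slits for the sheets $1,2$, and one slit for the sheets $1,i$ for each $i\geq3$. An embedded arc which joins two branch points of type $(1\,i)$ and crosses no slit lifts to a closed curve. The half twist along the arc acts by the transvection in this curve.

A chain of $2s+1$ arcs through the branch points of type $(1\,2)$, containing the slits of that type, gives a chain of cycles which spans a space of dimension $2s$. Next take $i\geq2$ and an element $a$ of a standard symplectic basis of $H_1(C)$. Join the ends of the first slit of type $(1\,i)$ by an arc which runs once along $a$ and does not cross the chain. The resulting cycle $\delta_{a,i}$ is $\pm(a_1-a_i)$ plus a sum of loops around slits, where $a_i$ is the copy of $a$ on sheet $i$.

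All these cycles together span $\ker\psi_*$. If $a,b$ is a dual pair, then $\delta_{a,i}\cdot\delta_{b,j}\neq0$ for all $i,j$. The cycle $\delta_{a,2}$ meets the second cycle of the chain once. So the intersection graph is connected. Identify the symplectic Lie algebra with $\operatorname{Sym}^2\ker\psi_*$. The Lie algebra of the monodromy contains $\delta^2$ for each of our cycles. Taking brackets along paths in the graph, it contains all products $\delta\delta'$.
\end{proof}

\begin{definition}
Let $Z$ be an irreducible closed subvariety of $\Pic(\tC)$ and let $L\in Z$ be general. The \textbf{twisting codimension} $u(Z)$ is the codimension at the origin of
\[ \{\alpha\in J: L\otimes\psi^*\alpha\in Z\}\subset J. \]
For an irreducible closed substack of $\Bun_n$ we use $V\otimes\alpha$ in place of $L\otimes\psi^*\alpha$.
\end{definition}

Thus $0\leq u(Z)\leq g$, and $Z\otimes\psi^*J$ has dimension $\dim Z+u(Z)$.

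\begin{strategy}
Limit linear series alone do not give the right bound, since the special fiber carries large families which do not smooth. We follow one component $Z$ into the special fiber. By Lemma \ref{lem:monodromy} its class is so symmetric that its limit has to contain a line bundle which is general on many elliptic components. This gives a lower bound for $\codim Z$ which improves as $u(Z)$ grows. So a large component is almost invariant under $J$. Back on the smooth curve, this produces a subbundle containing all the sections, and it remains to show that the subbundle has rank one.
\end{strategy}

\section{Degenerating a general cover}

The tableaux in the next proof, and the strip of boxes used to bound them, come from \cite{Pflueger}. Step 2 rests on the nondegeneracy of subvarieties of abelian varieties in the sense of Ran \cite{Ran}.

\begin{proposition}\label{prop:key}
Let $\tC\to C$ be a very general member of $\cH$ and let $1\leq k\leq l$. Let $Z\subset W(k,l)$ be an irreducible closed subvariety of codimension $c$ in the Picard variety, and put $u=u(Z)$. Assume that $c<kl$ or $u=0$. Then
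\begin{align}
c&\geq(n-1)g+l+u\left(1-\tfrac nk\right),\label{eq:first}\\
c&\geq\kappa(k,l)+u\left(1-\tfrac nk\right)-n\sqrt{nu}-n^2.\label{eq:second}
\end{align}
\end{proposition}

\begin{proof}
There are only countably many Hilbert schemes. So we may assume that $Z$ moves, with constant $c$ and $u$ and inside $W(k,l)$, in a family over a finite \'etale cover of a dense open subset of $\cH$. Identify the Picard variety with the Jacobian by a translation. The image $\bar Z\subset P$ of $Z$ has dimension $\delta=h-c-g+u$. Its class is fixed by a subgroup of finite index in the monodromy group. By Lemma \ref{lem:monodromy} and the invariant theory of the symplectic group, it is a positive multiple of a power of a polarization $\xi$.

\medskip
\textbf{Step 1: The special fiber.} Let $R=\PP^1$. Attach copies $C_1,\dots,C_n$ of $C$, at the point $p$, to the $n$-th roots of unity $p_1,\dots,p_n\in R$. At $q_0=\infty\in R$ attach a chain of elliptic curves $E_1,\dots,E_s$. Here $E_i$ carries the points $q_{i-1}$ and $q_i$, and their difference has order exactly $n$. The resulting curve $\tC_0$ has compact type and genus $h$.

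The map $z\mapsto z^n$ on $R$, and the maps $E_i\to\PP^1$ of degree $n$ totally ramified at $q_{i-1}$ and $q_i$, make $\tC_0$ an admissible cover of $C$ with a chain of rational curves attached at $p$. Smooth this cover \cite{HM} and split the non-simple branch points. The local monodromies are transpositions generating a transitive group, so we obtain members of $\cH$. Hence the stable map $\tC_0\to C$ which contracts $R$ and the $E_i$ lies in the closure of $\cH$.

Choose a one-parameter degeneration to this stable map whose generic point lies in the open set above. After a base change $Z$ is defined over it. The Jacobians form an abelian scheme with special fiber $J^n\times\prod E_i$, and $\psi^*J$ specializes to the diagonal of $J^n$. So the special fiber $P_0$ of $P$ surjects onto $A=\prod E_i$. Let $Z_0$ be the limit of $Z$. It has pure codimension $c$.

\medskip
\textbf{Step 2: A good limit line bundle.} The limit of $\bar Z$ is supported on the image of $Z_0$, and its class is still a positive multiple of a power of $\xi$. Let $H$ be the pullback to $P_0$ of an ample class on $A$, and put $j=\min\{\delta,s\}$. The limit of $\bar Z$ has positive intersection with $H^j\xi^{\delta-j}$. Therefore some component $Z'$ of $Z_0$ has an image in $A$ of codimension at most
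\[ t=\max\{s-\delta,0\}=\max\{c-(n-1)g-u,\ 0\}. \]

Let $L\in Z'$ be general, and write $L_X$ for its aspect of degree $d=h-1+k-l$ on a component $X$. Call $E_i$ \textbf{special} if $L_{E_i}\cong\OO((d-b)q_{i-1}+bq_i)$ for some integer $b$. Only finitely many line bundles have this form. So at most $t$ of the $E_i$ are special.

Put $w=\sum_iw(L_{C_i})$. Theorem \ref{thm:pointed} gives $w\leq c$. By semicontinuity of fiber dimension, the fiber of $Z_0\to P_0$ has dimension at least $g-u$ at $L$. Near $L$ this fiber lies in $Z'$, and it is contained in a coset of the diagonal. Hence the projection of $Z'$ to each $\Pic(C_i)$ has codimension at most $u$. Applying Theorem \ref{thm:pointed} again we obtain
\begin{equation}\label{eq:w}
w\leq\min\{c,\ nu\}.
\end{equation}

\medskip
\textbf{Step 3: The tableau.} The line bundle $L$ underlies a crude limit linear series with $k$ sections \cite{EH86}. Thus at each node the $j$-th smallest vanishing order on one side and the $j$-th largest on the other add up to at least $d$. Put $E_0=R$. Let $b^i_1>\dots>b^i_k$ be the vanishing orders at $q_i$ of the aspect on $E_i$, and define
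\[ \lambda^i_j=b^i_j-(d-ng-i-j+1). \]
These numbers are nonincreasing in $j$. From $b^s_k\geq0$ we get $\lambda^s_j\geq l$ for all $j$.

On $C_i$ the $j$-th largest vanishing order at $p$ is at most $d-s_j$. So on $R$ the $j$-th smallest order at $p_i$ is at least $s_j$. Consider the subspace of dimension $m$ of the aspect on $R$ which vanishes most at $q_0$. Its ramification weight at $p_i$ is at least $mg-w(L_{C_i})$. Its weight at $q_0$ is $m(d-ng-m+1)+\lambda^0_1+\dots+\lambda^0_m$. By the Pl\"ucker formula its total weight is $m(d-m+1)$. It follows that
\begin{equation}\label{eq:pluecker}
\lambda^0_1+\dots+\lambda^0_m\leq w\qquad(1\leq m\leq k).
\end{equation}

For $i\geq1$ and each $j$, the aspect on $E_i$ contains a nonzero section vanishing to order at least $d-b^{i-1}_j$ at $q_{i-1}$ and at least $b^i_j$ at $q_i$. Hence $b^i_j\leq b^{i-1}_j$. In case of equality $E_i$ is special, and $L_{E_i}$ determines $b^i_j$ modulo $n$. In other words $\lambda^i_j\leq\lambda^{i-1}_j+1$, and equality implies that $E_i$ is special and that $\lambda^i_j-j$ lies in a residue class modulo $n$ which depends only on $i$.

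Consider the boxes $(j,y)$ with $1\leq j\leq k$ and $1\leq y\leq l$. Call a box \textbf{initial} if $y\leq\lambda^0_j$. The initial boxes form a Young diagram, which has at most $w$ boxes by \eqref{eq:pluecker}. Label every other box with the least $i$ such that $\lambda^i_j\geq y$. Each label is the index of a special component, so there are at most $t$ labels. Boxes with the same label have the same value of $y-j$ modulo $n$. Labels increase strictly along rows. They increase weakly along columns, and then strictly because $n\geq2$.

\medskip
\textbf{Step 4: Counting labels.} A label occurs at most once in a row, so
\begin{equation}\label{eq:rows}
kl\leq w+kt.
\end{equation}
If $c<kl$ or $u=0$, then $w<kl$ by \eqref{eq:w}. So $t>0$, which means $c=(n-1)g+u+t$. Now \eqref{eq:first} follows from \eqref{eq:w} and \eqref{eq:rows}.

Let $\Sigma$ consist of the boxes $(j,y)$ with $j<k$ and $0\leq y-j\leq n-1$, together with the boxes $(k,y)$ with $y\geq k$. Since $k\leq l$,
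\[ |\Sigma|\geq(n-1)(k-1)+l-\tbinom{n-1}{2}. \]
If two boxes of $\Sigma$ have the same value of $y-j$ modulo $n$, then one of them is weakly above and to the left of the other. So the labels occurring in $\Sigma$ are distinct. A row of $\Sigma$ can contain an initial box only if its index is at most $\sqrt w$, and the last row contains at most $w/k$ initial boxes. Hence $t\geq|\Sigma|-n\sqrt w-w/k$. Together with \eqref{eq:w} this gives \eqref{eq:second}.
\end{proof}

Choose $u_n$ such that $u/(n+1)>n\sqrt{nu}+n^2$ for all $u>u_n$. For $k>n$ we have $1-n/k\geq1/(n+1)$, so \eqref{eq:second} implies:

\begin{corollary}\label{cor:almost}
In the situation of Proposition \ref{prop:key}, if $k>n$ and $c\leq\kappa(k,l)$, then $u(Z)\leq u_n$.
\end{corollary}

\section{Linear series on a general cover}\label{sec:covers}

We first turn a bound on the twisting codimension into a subbundle. Arguments of this kind go back to Raynaud \cite{Raynaud}.

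\begin{lemma}\label{lem:sub}
Let $Z$ be an irreducible closed subset of $\cB(k,l)$ or of $W(k,l)$. Let $u\geq u(Z)$ be an integer, put $b=n(u+n)$ and assume $l>b$. Let $V$ be a general member of $Z$, respectively its pushforward to $C$. Then $V$ has a subbundle $F$ with
\[ 0<\rk F<n,\qquad H^0(F)=H^0(V),\qquad\chi(F)\geq k-b. \]
\end{lemma}

\begin{proof}
Let $S\subset J$ be an irreducible subvariety through the origin, of codimension at most $u$, such that twisting by $S$ keeps our member inside $Z$. For general $\beta\in\Pic^j(C)$ put $\varphi(j)=h^0(V\otimes\beta)$. Let $F_\beta\subset V$ be the subbundle such that $F_\beta\otimes\beta$ is generically generated by $H^0(V\otimes\beta)$. Its rank is $m_j=\varphi(j)-\varphi(j-1)$. Since $F_\beta\subset F_{\beta(x)}$, the $m_j$ are nondecreasing.

For $j\geq u$, a general $\beta$ has the form $\alpha(D)$ with $\alpha\in S$ general and $D\geq0$. So $\varphi(j)\geq k$ and $m_j\geq1$. For $u\leq j\leq u+n$ we get $h^1(V\otimes\beta)\geq l-nj>0$. Twisting by a general point lowers a nonzero $h^1$, so $m_{j+1}<n$. Hence $m_j=m_{j+1}$ for some $j$ with $u\leq j<u+n$.

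For this $j$ and general $\beta,x,x'$ we have $F_\beta=F_{\beta(x)}=F_{\beta(x-x')}$. The differences $x-x'$ generate $J$. So $F=F_\beta$ is independent of the general $\beta$ of degree $j$ or $j+1$. Moreover $h^0(F\otimes\beta(x))-h^0(F\otimes\beta)=\rk F$ for general $\beta$ of degree $j$, which forces $h^1(F\otimes\beta)=0$. Thus
\[ \chi(F)=\varphi(j)-j\rk F\geq k-b. \]
Finally, for general $\alpha\in S$ and $D$ of degree $j$, all sections of $V\otimes\alpha(D)$ lie in $F\otimes\alpha(D)$. Hence all sections of $V\otimes\alpha$ lie in $F\otimes\alpha$. So the members of $Z$ with the required property are dense, and the property is constructible.
\end{proof}

\begin{lemma}\label{lem:induced}
Let the cover be very general and let $Z$ be a component of $W(k,l)$ of codimension $c$. Let $u\geq u(Z)$ be an integer and put $b=n(u+n)$. If
\[ l-k\geq n(b+n+1)\qquad\text{and}\qquad c-u(Z)\leq\kappa(k,l), \]
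then $Z$ is contained in the induced locus.
\end{lemma}

\begin{proof}
Take $L\in Z$ general and $F\subset\psi_*L$ as in Lemma \ref{lem:sub}. If $F$ is a line bundle, then $h^0(F)\geq k$ and there is a nonzero map $\psi^*F\to L$. So $L$ is induced.

Suppose $\rk F\geq2$. Put $j=b+n+1$ and $\hat Z=Z\otimes\psi^*\Pic^j(C)$. This has codimension $c-u(Z)$, and $u(\hat Z)=0$. Applying Riemann-Roch to the twists of $F$ gives $\hat Z\subset W(k_1,l_1)$, where
\[ k_1=k-b+2j,\qquad l_1=l-b-(n-2)j. \]
The hypothesis on $l-k$ says that $k_1\leq l_1$. By \eqref{eq:second},
\[ c-u(Z)\geq\kappa(k_1,l_1)-n^2=\kappa(k,l)+n(j-b)-n^2>\kappa(k,l), \]
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem A]
Only finitely many pairs $(r,d)$ matter, so we may take the cover very general. Let $Z$ be a component of $W(k,l)$ of codimension $c$, and put $u=u(Z)$. If $c=kl$, then $Z$ has dimension $\rho(h,r,d)$. Recall also that $\dim W^r_d(\tC)\geq\rho(h,r,d)$ whenever this number is nonnegative \cite{ACGH}.

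(i) Assume $c<kl$. For $k>n$ we minimize \eqref{eq:second} over $u$ and get
\[ c\geq\kappa-\tfrac14n^3(n+1)-n^2\geq\iota-n^4. \]
For $k\leq n$ we put $u\leq g$ into \eqref{eq:first}. With \eqref{eq:iota} this gives $c\geq l+\frac{k-1}{k}ng\geq\iota-n^2$.

(ii) Here the induced locus has dimension $h-\kappa=d-nr-(n-1)g$. So we only have to consider components with $c<kl$ and $c\leq\kappa$. For these $u\leq u_n$ by Corollary \ref{cor:almost}. Since $l-k=h-1-d$, Lemma \ref{lem:induced} applies with $u_n$ once $\gamma_n$ is large. Hence $Z$ is induced.

(iii) If $\gamma_n$ is large, Lemma \ref{lem:induced} applies with the bound $u(Z)\leq g$. For $d\geq n(g+r)$, a component which is not induced then has $c>\kappa\geq\iota$, so it is smaller than the induced locus. For $d<n(g+r)$ we have $\kappa>h-g$. On the other hand $c-u(Z)=\codim(Z\otimes\psi^*J)\leq h-g$. So in this case every component is induced.
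\end{proof}

\section{Vector bundles on a general curve}\label{sec:bundles}

Spectral curves let us move a component of $\cB(k,l)$ to a general cover.

\begin{lemma}\label{lem:transfer}
Let $Z$ be a component of $\cB(k,l)$. For some $h>ng$, the locus $W(k,l)$ of a very general cover of genus $h$ has a component with the same codimension and the same twisting codimension as $Z$.
\end{lemma}

\begin{proof}
Let $V\in Z$ be general. Take a line bundle $N$ of very large degree and a general $\phi\in H^0(\End(V)\otimes N)$. These sections separate first order jets, so the discriminant of $\phi$ is reduced. Hence the spectral cover $\psi\colon\tC\to C$ is smooth and simply branched. We have $\psi_*\OO_{\tC}=\bigoplus_{i=0}^{n-1}N^{-i}$, and $V=\psi_*L$ for a line bundle $L$ \cite{BNR}. The shape of $\psi_*\OO_{\tC}$ shows that $\tC$ is connected and that $\psi$ has no nontrivial \'etale subcover. A simply branched cover with these properties has monodromy $S_n$. So $\psi\in\cH$.

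Consider the differential $H^1(\OO_{\tC})\to H^1(\End(V))$ of $\psi_*$ at $L$. On the summand $H^1(N^{-1})$ it is dual to
\[ H^0(\End(V)\otimes K_C)\to H^0(K_C\otimes N),\qquad\eta\mapsto\tr(\eta\phi). \]
For $\eta\neq0$, the equation $\tr(\eta\phi)=0$ imposes more than $h^0(\End(V)\otimes K_C)$ conditions on $\phi$ once $\deg N$ is large. So this map is injective for general $\phi$, and $\psi_*$ is smooth at $L$.

It follows that the map from the universal Picard stack over $\cH$ to $\cH\times\Bun_n$ is smooth, hence open, near $(\psi,L)$. A very general cover therefore has a line bundle at which pushforward is smooth and whose pushforward is general in $Z$. The component of $W(k,l)$ through it has the required properties.
\end{proof}

\begin{lemma}\label{lem:count}
Let $Z$ be a component of $\cB(k,l)$ of codimension $c$ and let $V\in Z$ be general. Then $h^0(V)=k$. Suppose that $V$ has a subbundle $F$ of rank $m<n$ with $H^0(F)=H^0(V)$ and $h^1(F)=a$, whose Petri map has rank at least $\mu$. Then
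\begin{equation}\label{eq:count}
c\geq m(n-m)(g-1)+(n-m)k+ml-na+\mu.
\end{equation}
\end{lemma}

\begin{proof}
Consider the bundles $V''$ obtained by inclusions $V\supset V'\subset V''$ of colength one. They form an irreducible family containing $V$. All of them have $h^0\geq h^0(V)-1$, and the general one has equality because $h^1(V')>0$. If $h^0(V)>k$, this family would lie in $Z$, contradicting the generality of $V$.

The stack of extensions $0\to F\to V\to Q\to0$ is smooth over $\Bun_m\times\Bun_{n-m}$ and has dimension $\dim\Bun_n+\chi(F^\vee\otimes Q)$. Here $\chi(F)=k-a$ and $\chi(Q)=a-l$, so
\[ -\chi(F^\vee\otimes Q)=m(n-m)(g-1)+(n-m)k+ml-na. \]
The conditions on $F$ have codimension at least $\mu$ in $\Bun_m$.
\end{proof}

\begin{proof}[Proof of Theorem B]
The locus $\cB(k,l)$ contains direct sums of line bundles. So it is nonempty, of codimension at most $kl$. Suppose $\iota<kl$, which implies $k\geq2$. Put $a=0$ if $k>n$ and $a=\lfloor g/k\rfloor$ if $k\leq n$. In the second case $ka\leq g\leq\iota<kl$ by \eqref{eq:iota}, so $a<l$ in both cases. Take extensions of a general $Q$ with $\chi(Q)=a-l$ by a line bundle $F$ with $h^0(F)=k$ and $h^1(F)=a$. Then $H^0(Q)=0$, so $F$ is recovered as the subbundle generated by the sections. By the count in Lemma \ref{lem:count}, these bundles form a locus of codimension $\kappa+(k-n)a=\iota$. Thus $\codim\cB(k,l)\leq\min\{kl,\iota\}$.

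Now let $Z$ be a component of codimension $c$ with $c<kl$ and $c\leq\iota$, and let $V\in Z$ be general. We must show that $c=\iota$ and that $V$ is as described in the theorem. In both cases below we find a subbundle $F$ as in Lemma \ref{lem:count}. If it has rank one, then $\mu=ka\leq g$, and \eqref{eq:count} gives $c\geq\kappa+(k-n)a\geq\iota$. So we only have to consider $m\geq2$.

\medskip
\textbf{The case $k>n$.} By Lemma \ref{lem:transfer}, the inequality \eqref{eq:first} and Corollary \ref{cor:almost} hold for $Z$. The former gives $l^2\geq kl>c\geq g$, so $l\geq\sqrt{\gamma_n}$. The latter gives $u(Z)\leq u_n$. Put $b=n(u_n+n)$ and take $\gamma_n$ so large that $l>nb$. Lemma \ref{lem:sub} provides $F$ with $a\leq b$. We rewrite \eqref{eq:count} as
\[ c-\kappa\geq(m-1)(n-m-1)(g-1)+(m-1)(l-k)-na+\mu. \]
If $a\geq1$, the Petri map of $F$ is injective on $H^0(F)\otimes\sigma$ for each nonzero $\sigma\in H^0(K_C\otimes F^\vee)$. So we can take $\mu=k$, and get $c-\kappa\geq l-nb>0$. This is a contradiction. Hence $a=0$, and the inequality forces $c=\kappa=\iota$, $k=l$ and $m=n-1$. Since $H^1(F)=0$, all sections of $K_C\otimes V^\vee$ lie in the line subbundle $K_C\otimes(V/F)^\vee$.

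\medskip
\textbf{The case $k\leq n$.} Let $F_0\subset V$ be the subsheaf generated by the sections, let $F$ be its saturation and $m$ its rank. If $m=k$, the Petri map of $V$ is injective and $c=kl$. So we may assume $2\leq m<k$. Put $D=\det F_0$ and $\theta=(k-m)/(k-m+1)$. General sections of $F_0$ give exact sequences
\[ 0\to\OO^{m-1}\to F_0\to D\to0,\qquad0\to D^{-1}\to\OO^{m+1}\to F_0\to0. \]
The first shows that $h^0(D)\geq k-m+1\geq2$. By the Brill-Noether theorem $h^1(D)\leq(1-\theta)g$, and hence $e=\deg F\geq\deg D\geq\theta g$. Petri's theorem and the base point free pencil trick give $h^1(D^2)=0$.

Restrict the Petri map of $F$ to the $m+1$ sections of the second sequence. Its kernel is then $H^0(K_C\otimes F^\vee\otimes D^{-1})$. By the first sequence this has dimension at most $h^1(F_0\otimes D)\leq(m-1)h^1(D)$. So we can take $\mu=(m+1)a-(m-1)(1-\theta)g$. Using $a=k+m(g-1)-e\geq mg-e$ in \eqref{eq:count}, we find
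\begin{align*}
c&\geq ml+(n-m)e+a-(m-1)(1-\theta)g\\
&\geq ml+(n-m-1)e+mg-(m-1)(1-\theta)g\ \geq\ ml+\big((n-2)\theta+1\big)g.
\end{align*}
On the other hand \eqref{eq:iota} gives
\[ c\leq\tfrac{m-1}{k-1}\,kl+\tfrac{k-m}{k-1}\,\iota\leq ml+\tfrac{k-m}{k}\,ng+n^2. \]
The coefficients of $g$ in these two bounds differ by
\[ n\theta\,\tfrac{m-1}{k}+1-2\theta\geq1-\theta\geq\tfrac1n. \]
Hence $g\leq n^3$. For large $\gamma_n$ this forces $l\geq\gamma_n>ng+n^2$. But then $c\geq2l>\iota$ by \eqref{eq:iota}, a contradiction.
\end{proof}

\section{Hitchin spectral curves}\label{sec:spectral}

Let $\tC$ be the spectral curve of a general point of $\bigoplus_{i=1}^nH^0(K_C^i)$. The dimension of this space and the genus of $\tC$ both equal $h=n^2(g-1)+1$. By \cite{Hitchin,BNR}, the Picard stack of $\tC$ is the corresponding fiber of the stack of Higgs bundles $(V,\phi)$. Here $V=\psi_*L$ has degree $\deg L-n(n-1)(g-1)$, and no proper subbundle of $V$ is invariant under $\phi$.

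\begin{lemma}\label{lem:simple}
The line bundles in $W(k,l)$ with simple pushforward form a locus of codimension at least $\codim\cB(k,l)$. The line bundles whose pushforward is not simple form a locus of codimension at least $(2n-2)(g-1)-n+1$.
\end{lemma}

\begin{proof}
We have $h^0(\End(V)\otimes K_C)=h^0(\End(V))+h-1$. Over the simple bundles the Higgs stack is therefore a vector bundle. The first claim follows by passing to a general Hitchin fiber.

For the second we use the Jordan stratification of \cite[Section 3]{Schiffmann}. It shows that the stack of vector bundles with a nilpotent endomorphism of given generic Jordan type has dimension at most $(g-1)z$, where $z$ is the dimension of the centralizer of a matrix of that type. The centralizer of a nonscalar matrix has dimension at most $(n-1)^2+1$. Decomposing into generalized eigenbundles, we see that the bundles with a nonscalar endomorphism form a stack of dimension at most
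\[ \nu=((n-1)^2+1)(g-1)+n. \]
So the Higgs bundles with $V$ not simple form a stack of dimension at most $\nu+h-1$. A general Hitchin fiber has dimension $h-1$ and meets it in dimension at most $\nu-1$. The codimension is thus at least $h-\nu$.
\end{proof}

\begin{proof}[Proof of Theorem C]
The case $r=0$ is clear, so let $k\geq2$.

\medskip
\textbf{The case $d<n(g+r)$.} The hypothesis on $r$ gives $d<(n-1)(2g-2)$. Suppose that $V=\psi_*L$ has two sections which are generically independent. Since no proper subbundle is invariant, applying $\phi$ repeatedly gives a generic isomorphism $\bigoplus K_C^{-j_i}\to V$ with $j_1=j_2=0$ and $j_i\leq i-2$ for $i\geq3$. Then $\deg V\geq-(n-1)(n-2)(g-1)$, that is $d\geq(n-1)(2g-2)$. This is impossible. So all sections lie in a line subbundle, and $W^r_d(\tC)=I^r_d(\tC)$.

\medskip
\textbf{The case $d\geq n(g+r)$.} Now the induced locus has codimension $\iota$, and we have to show
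\begin{equation}\label{eq:goal}
\codim W(k,l)\geq\min\{kl,\ \iota(k,l)\}.
\end{equation}
Let $l_0\geq k$ be minimal with $kl_0\geq\iota(k,l_0)$. Beyond $l_0$ the right side of \eqref{eq:goal} grows by one with each increase of $l$. The left side grows by at least one, because $W(k,l+1)+\tC\subset W(k,l)$. So we may assume $l\leq l_0$. By Theorem B and Lemma \ref{lem:simple} it then suffices to check that
\[ \iota(k,l_0)\leq(2n-2)(g-1)-n+1. \]

If $l_0=k$, then $\iota(k,l_0)\leq(n-1)(g-1)+nk\leq(2n-3)(g-1)$, which is enough. If $l_0>k$, put $\iota'=\iota(k,l_0-1)=\iota(k,l_0)-1$. Then $k^2\leq k(l_0-1)<\iota'$. Combining this with \eqref{eq:iota} gives $\iota'\leq ng+2nk\leq ng+2n\sqrt{\iota'}$. Since $2n-2>n$, the required inequality holds for large $g$.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{ACGH} E. Arbarello, M. Cornalba, P. Griffiths and J. Harris, \emph{Geometry of algebraic curves I}, Springer, 1985.

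\bibitem{NBH} P. Asefi Nazarlou, A. Bajravani and G. H. Hitching, \emph{Martens and Mumford theorems for higher rank Brill-Noether loci}, arXiv:2412.12719.

\bibitem{BNR} A. Beauville, M. S. Narasimhan and S. Ramanan, \emph{Spectral curves and the generalised theta divisor}, J. Reine Angew. Math. 398 (1989).

\bibitem{BF} A. Bertram and B. Feinberg, \emph{On stable rank two bundles with canonical determinant and many sections}, in Algebraic geometry (Catania, 1993/Barcelona, 1994), Dekker, 1998.

\bibitem{BGN} L. Brambila-Paz, I. Grzegorczyk and P. E. Newstead, \emph{Geography of Brill-Noether loci for small slopes}, J. Algebraic Geom. 6 (1997).

\bibitem{Bud} A. Bud, \emph{Prym-Brill-Noether theory for ramified double covers}, arXiv:2411.00716.

\bibitem{EH86} D. Eisenbud and J. Harris, \emph{Limit linear series: basic theory}, Invent. Math. 85 (1986).

\bibitem{EH87} D. Eisenbud and J. Harris, \emph{The Kodaira dimension of the moduli space of curves of genus $\geq23$}, Invent. Math. 90 (1987).

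\bibitem{Gieseker} D. Gieseker, \emph{Stable curves and special divisors: Petri's conjecture}, Invent. Math. 66 (1982).

\bibitem{GHS} T. Graber, J. Harris and J. Starr, \emph{A note on Hurwitz schemes of covers of a positive genus curve}, arXiv:math/0205056.

\bibitem{HM} J. Harris and D. Mumford, \emph{On the Kodaira dimension of the moduli space of curves}, Invent. Math. 67 (1982).

\bibitem{Hitchin} N. Hitchin, \emph{Stable bundles and integrable systems}, Duke Math. J. 54 (1987).

\bibitem{JR} D. Jensen and D. Ranganathan, \emph{Brill-Noether theory for curves of a fixed gonality}, Forum Math. Pi 9 (2021).

\bibitem{LLV} E. Larson, H. Larson and I. Vogt, \emph{Global Brill-Noether theory over the Hurwitz space}, arXiv:2008.10765.

\bibitem{Larson} H. Larson, \emph{A refined Brill-Noether theory over Hurwitz spaces}, Invent. Math. 224 (2021).

\bibitem{LV} H. Larson and S. Vemulapalli, \emph{Brill-Noether theory of smooth curves in the plane and on Hirzebruch surfaces}, arXiv:2408.12678.

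\bibitem{Nollau} C. Nollau, \emph{Towards Brill-Noether theory for spectral curves}, arXiv preprint, 2024.

\bibitem{Pflueger} N. Pflueger, \emph{Brill-Noether varieties of $k$-gonal curves}, Adv. Math. 312 (2017).

\bibitem{Ran} Z. Ran, \emph{On subvarieties of abelian varieties}, Invent. Math. 62 (1981).

\bibitem{Raynaud} M. Raynaud, \emph{Sections des fibr\'es vectoriels sur une courbe}, Bull. Soc. Math. France 110 (1982).

\bibitem{Schiffmann} O. Schiffmann, \emph{Indecomposable vector bundles and stable Higgs bundles over smooth projective curves}, Ann. of Math. 183 (2016).

\bibitem{Schwarz} I. Schwarz, \emph{Brill-Noether theory for cyclic covers}, J. Pure Appl. Algebra 221 (2017).

\bibitem{Teixidor} M. Teixidor i Bigas, \emph{Brill-Noether theory for stable vector bundles}, Duke Math. J. 62 (1991).

\end{thebibliography}

\end{document}
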